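\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conjec}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\HK}{hyper-K\"ahler}
\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\VV}{\mathbb V}
\newcommand{\oo}{\mathcal O}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Kum}{Kum}
\title{On hyper-K\"ahler fourfolds with an isotropic class}
\author{Claude}
\date{Autonomous unpublished manuscript}
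\begin{document}

\begin{abstract}
We prove that a \HK{} fourfold whose Beauville--Bogomolov form represents zero is a deformation of the Hilbert square of a $K3$ surface or of a generalized Kummer fourfold. This classifies, up to deformation, the \HK{} fourfolds with a Lagrangian fibration, with no assumption on the Betti numbers. In particular, none of them has $b_2=4$.
\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the classification of \HK{} fourfolds up to deformation.
\begin{defn}
A compact K\"ahler manifold is \emph{\HK} if it is simply connected and its holomorphic two-forms are the multiples of one symplectic form $\sigma$.
\end{defn}
Two deformation types are known in dimension four \cite{Bea}: the type $K3^{[2]}$, with $b_2=23$, and the generalized Kummer type $\Kum_2$, with $b_2=7$. For any \HK{} fourfold $X$, the group $H^2(X,\ZZ)$ carries the Beauville--Bogomolov form, of signature $(3,b_2-3)$. A non-zero integral class $l$ is \emph{isotropic} for this form exactly when $\int_Xl^4=0$. Guan \cite{Gua} proved that $b_2=23$ or $3\leq b_2\leq 8$. The following is a well-known open problem.
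\begin{conjec}\label{conj}
Every \HK{} fourfold is of type $K3^{[2]}$ or $\Kum_2$.
\end{conjec}
O'Grady \cite{OG} considered the fourfolds with the same form and Fujiki constant as $K3^{[2]}$. He studied the map to $\PP^5$ given, on a general deformation, by an ample class of square $2$. Kapustka \cite{Kap} proved that if this map is birational onto its image, then its base locus is finite of length at most $3$ and its image has degree between $9$ and $12$.

The birational case was eliminated by Debarre, Huybrechts, Macr\`i and Voisin \cite{DHMV}. They showed that $X$ is of type $K3^{[2]}$ whenever it has an isotropic class $l$ and an integral class $m$ with $\int_Xl^2m^2=2$. Fu, Wang and Zheng \cite[Thm.~1.1]{FWZ1} then proved that $b_2=23$ implies type $K3^{[2]}$. According to a note in \cite[\S1]{FWZ1}, a recent preprint, cited there as [Baj26], claims Conjecture \ref{conj} for $b_2\geq5$. We have not seen that preprint and do not use it, and we claim no priority for that range.

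Our aim is to prove Conjecture \ref{conj} for every fourfold with an isotropic class. By Meyer's theorem this includes all fourfolds with $b_2\geq5$. It also includes the isotropic case with $b_2=4$, which the statements above leave open.

\section{The program of Lagrangian fibrations}\label{program}
Sawon \cite{Saw1} proposed to classify \HK{} manifolds by deforming them to Lagrangian fibrations. The first step of this program is now available.
\begin{thm}[Engel--Mauri {\cite[Thm.~1.2]{EM}}]\label{SYZ}
On a \HK{} manifold, some power of any nef line bundle with isotropic class defines a Lagrangian fibration.
\end{thm}
Our main result completes the program in dimension four.
\begin{thm}\label{main}
For a \HK{} fourfold $X$ the following are equivalent:
\begin{enumerate}
\item $H^2(X,\ZZ)$ contains an isotropic class;
\item some deformation of $X$ has a Lagrangian fibration;
\item $X$ is of type $K3^{[2]}$ or $\Kum_2$.
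\end{enumerate}
\end{thm}
The implications $(3)\Rightarrow(2)\Rightarrow(1)$ are classical. Assuming (1), we deform $X$ to a fibration over $\PP^2$ in abelian surfaces with a polarization of type $(1,d)$, and we argue according to $d$.
\begin{itemize}
\item In Section \ref{other} we exclude all $d\neq3,12$. Paramodular forms bound the number of singular fibres over a line from above, and the Radon transform bounds it from below. Most of the cases that survive these bounds produce an automorphism violating the Lefschetz formula.
\item In Section \ref{twelve} we determine the numerical type of the singular fibres for $d=12$.
\item In Section \ref{three} we encode the fibrations with $d=3,12$ by pairs of plane cubics. We deduce that $d=3$ and that $X$ is of type $\Kum_2$.
\end{itemize}
We do not settle Conjecture \ref{conj} for anisotropic forms. Section \ref{last} describes what is left.

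Several ingredients come from earlier work. The formula for the weighted discriminant goes back to Sawon \cite{Saw2}. It is combined in \cite{FWZ1} with cohomology on a line and with Igusa's cusp form, following Thier. The Radon transform is applied to Lagrangian fibrations in \cite{FWZ2}. The Lefschetz formula was applied to symplectic involutions of fourfolds in \cite{Cam}. Lemma \ref{tensor} is a form of Dias's equations for $(1,3)$-polarized surfaces \cite{Dia}. The description of twists by Brauer classes is modelled on \cite{Mar}.

\section{Preliminaries}\label{prelim}
\subsection{The model}
Let $X$ have an isotropic class. By \cite{FWZ1} we may assume $b_2\neq23$, so that $4\leq b_2\leq8$. Let $c_4$ be the Euler number of $X$, and put
$$N=252-c_4/12=248-b_2+b_3/4.$$
By \cite{Gua}, $b_3$ is divisible by $4$. It is at most $60,36,16$ for $b_2=4,5,6$, it is $0$ or $8$ for $b_2=7$, and it is $0$ for $b_2=8$. Hence $240\leq N\leq259$, and
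\begin{equation}\label{guan}
N\leq243\Rightarrow b_2\geq5,\qquad N\leq242\Rightarrow b_2\geq6,\qquad N=242\Rightarrow b_3=0.
\end{equation}
We rescale the Beauville--Bogomolov form $q$ by a positive real number so that
\begin{equation}\label{HS}
\int_X\alpha^4=3q(\alpha)^2,\qquad \int_Xc_2(X)\alpha^2=2\sqrt N\,q(\alpha).
\end{equation}
The second equality is the Hitchin--Sawon formula; see \cite{HS} and \cite[\S4]{DHMV}.

Deform $X$ so that its Picard group is generated by an isotropic class. This class is nef up to sign \cite{Huy}, so Theorem \ref{SYZ} applies. The fibration persists on the nearby deformations on which the class has type $(1,1)$ \cite{M3}. We choose a projective one of Picard number two. Its base is a plane \cite{Ou,HX}.

From now on $X$ is projective of Picard number two, and $f\colon X\to B=\PP^2$ is a Lagrangian fibration. We use the following notation.
\begin{itemize}
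\item $L=f^*\oo(1)$, and $\Delta\subset B$ is the discriminant.
\item $J\to B\setminus\Delta$ is the abelian scheme of translations, $\Lambda=H_1(J_b,\ZZ)$, and $\VV$ is the local system $\Lambda\otimes\QQ$.
\item The monodromy invariants in $H^2(J_b,\QQ)$ are the restrictions of classes on $X$, and they form a line \cite{M3}. This line is spanned by a polarization $\theta$ of type $(1,d)$, with kernel $K\cong(\ZZ/d)^2$.
\item $M$ is a rational ample class restricting to $\theta$, so $q(L,M)=\sqrt d$. Degrees of curves in fibres are taken with respect to $M$.
\item $\ell\subset B$ is a general line and $Y=f^{-1}(\ell)$.
\end{itemize}

\begin{lem}\label{reduced}
For every irreducible curve $\Gamma\subset B$, the divisor $f^*\Gamma$ is reduced and irreducible. The class $L$ is primitive.
\end{lem}
\begin{proof}
A component of $f^*\Gamma$ is orthogonal to $L$, hence proportional to $L$. By Zariski's lemma it is the only component. It has multiplicity one by \cite[Thm.~1.1]{Kim}; see also \cite{KV}.

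Thus a line bundle that is trivial on the generic fibre is a power of $L$. A proper root $L_0$ of $L$ would therefore be a non-trivial torsion bundle on the general fibre. The sheaves $R^if_*L_0$ are torsion free by Koll\'ar's theorem, so they would all vanish. This contradicts $\chi(L_0)=3$.
\end{proof}

\subsection{The singular fibres}\label{fibres}
The form $\sigma$ identifies the bundle $U$ of invariant one-forms on $J$ with $T_B$. The fibres over the generic points of $\Delta$ are reduced, so at these points $T_B$ is the bundle of invariant one-forms on the N\'eron model.

For a primitive $\delta\in\Lambda$, let $e$ be the positive generator of $\theta(\Lambda,\delta)$. It divides $d$. We call
$$t_\delta(x)=x+\tfrac1e\,\theta(x,\delta)\,\delta$$
a \emph{transvection of type $e$}. By the classification of singular fibres \cite{M1,HO}, each fibre over $\ell\cap\Delta$ is of one of two kinds; see \cite[\S2.2]{FWZ1} for the lattice formulas.
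\begin{itemize}
\item[(M)] The fibre is a cycle of $m$ ruled surfaces, and the monodromy is $t_\delta^m$. The singular locus consists of $m$ elliptic curves of degree $d/e$.
\item[(A)] The fibre is $(E\times C)/G$. Here $E$ is elliptic, $C$ is a Kodaira curve of type II, III or IV with Euler number $\varepsilon=2,3,4$, and $G$ has order $g\in\{1,\varepsilon-1\}$. After a base change of order $n=12/\varepsilon$, the scheme $J$ has good reduction $(E\times E')/G$. The monodromy is trivial on $H_1(E)$, and on $H_1(E')$ it is the Kodaira monodromy of order $n$. The singular locus is one elliptic curve of degree $d/\beta$, where $\beta=\theta\cdot E'$.
\end{itemize}
In case (A), the identity component of the special fibre of the N\'eron model maps into $E$. Hence, for a local coordinate $t$ on $\ell$,
\begin{equation}\label{neron}
\text{a one-form on the good reduction model that vanishes on $E$ is $O(t^{1/n})$ in $U$.}
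\end{equation}

We write each local monodromy as a product of transvections, which we call \emph{elementary}. In case (M) these are $m$ copies of $t_\delta$. In case (A), the group $\Gamma_1(g)\subset SL(H_1(E'))$ fixing $G$ acts on $\Lambda$. For $g=1$ we take the usual factorization into $\varepsilon$ transvections of $H_1(E')$, all of type $\beta$. For $g>1$ the monodromy is the product of parabolic generators at the two cusps of $\Gamma_1(g)$. These are transvections of types $\beta$ and $\beta/g$.

The ordered product of all elementary transvections over $\ell$ is the identity. Let $w_e$ be the number of those of type $e$. Put
$$w=\sum_ew_e,\qquad D=\sum_{x\in\ell\cap\Delta}\operatorname{rank}(T_x-1),$$
where $T_x$ is the local monodromy. A fibre with $c$ components contributes $c-1$ to $w-D$. In particular $D\leq w$.

\begin{lem}\label{mass}
Let $p$ denote a prime factor of $d$.
\begin{enumerate}
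\item We have $\sum_ew_e/e=2\sqrt{N/d}$. In particular $N/d$ is a rational square.
\item A transvection of type $e$ is non-trivial on $K[p]$ if and only if $p\nmid d/e$. It is non-trivial on $J[p]/K[p]$ if and only if $p\nmid e$.
\item The elementary transvections act irreducibly on $J[p]/K[p]$.
\item If they act irreducibly on one of these two planes, then at least four of them are non-trivial on it.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Near a critical point of $Y\to\ell$ there are Darboux coordinates with $f=(p_1,h(p_1,p_2,q_2))$ and $Y=\{p_1=0\}$. So the Hamiltonian vector fields give an exact sequence
$$0\to f^*\Omega_B|_Y\to T_Y\to f^*T_\ell\to\oo_\Sigma\to0,$$
where $\Sigma$ is the critical scheme. Hence $c_2(X)|_Y=c_2(Y)=[\Sigma]$. A fibre contributes $md/e$ or $\varepsilon d/\beta$ to $M\cdot\Sigma$. In both cases this is the sum of $d/e$ over its elementary transvections. By \eqref{HS} the total is $2\sqrt{Nd}$.

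(2) This is immediate in a symplectic basis of $\Lambda$.

(3) Otherwise a non-zero linear form on $\Lambda/p$ kills all the elementary vectors $\delta$. The first homology of a singular fibre is the quotient of $\Lambda$ by its vectors $\delta$. So we obtain a non-zero section of $R^1f_*\FF_p$ over the complement $B^\circ$ of a finite set. Put $X^\circ=f^{-1}(B^\circ)$. Then $H^1(X^\circ,\FF_p)=0$, and $H^2(B^\circ,\FF_p)\to H^2(X^\circ,\FF_p)$ is injective because $L$ is primitive. This contradicts the Leray sequence (compare \cite[Lem.~4.1]{FWZ1}).

(4) The elementary transvections define an irreducible local system of rank two on a punctured sphere. Its first intersection cohomology has dimension equal to the number of non-trivial ones minus $4$.
\end{proof}

\subsection{The general fibre}
\begin{prop}\label{general}
The period map of $J$ is generically finite, the very general fibre has Picard number one, and the monodromy is Zariski dense in $Sp_4$.
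\end{prop}
\begin{proof}
By \cite{Bak} the period map is constant or generically finite. Suppose that it is constant. Then the monodromy group is finite and all singular fibres over $\ell$ are of kind (A). The group acts irreducibly on $\Lie J_b$, because its invariants in $H^2(J_b)$ form a line. It acts on $\PP(\Lie J_b)$ through a group generated by rotations of order at least $3$.

Fix a singular fibre and consider the orbit of the point $\Lie E'$. If it had at most two points, these would be fixed by the squares of the generators, hence by the generators. If it had three points, the square of the generator attached to $E'$ would fix all three. Both are impossible, so we find four lines in the orbit.

Four unit vectors in $\CC^2$ satisfy $\sum_{i,j}|\langle v_i,v_j\rangle|^2\geq8$. So two of them satisfy $|\langle v_i,v_j\rangle|^2\geq1/3$. The product of the corresponding conjugates of $E'$ is isogenous to $J_b$, and the pull-back of $\theta$ to it has Euler characteristic $\beta^2(1-|\langle v_i,v_j\rangle|^2)$. Therefore $d\leq\frac23\beta^2$.

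By \eqref{neron}, a flat section of $\det U=\oo(3)$ vanishes to order at least $\varepsilon/12$ at each singular fibre. So $\sum\varepsilon\leq36$. Lemma \ref{mass}(1) now gives
$$2\sqrt N=\sum\varepsilon\sqrt d/\beta\leq36\sqrt{2/3},$$
that is, $N\leq216$. This is a contradiction.

So the period map is generically finite, and the very general fibre has Picard number at most two. If it were two, the class orthogonal to $\theta$ would span a non-trivial sign representation in $\bigwedge^2\VV$. But no local monodromy has eigenvalue $-1$ on $\bigwedge^2\VV$. Thus the Picard number is one and the Mumford--Tate group is $GSp_4$. The last assertion follows from \cite{And}.
\end{proof}

\subsection{The Radon transform}
For $b\in B$ let $b^\vee\subset B^\vee$ be the dual line. We use the following theorem \cite[\S5]{Bry}: modulo constant sheaves, the Radon transform is an equivalence between perverse sheaves on $B$ and on $B^\vee$, and its inverse is the Radon transform in the other direction. The proof uses only Artin vanishing and the inversion formula, so it is valid over any field of coefficients.

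\begin{lem}\label{radon}
As $\ell$ varies, $IH^1(\ell,\VV)$ is the sum of a constant system and a non-constant, absolutely irreducible system $V$ with finite monodromy. Its rank $r$ satisfies
$$r\geq1,\qquad w\geq D\geq6+b_2+r.$$
As $b$ varies, $IH^1(b^\vee,V)$ is the sum of $\VV$ and a constant system of rank at most $b_3$.
\end{lem}
\begin{proof}
The space $IH^1(\ell,\VV)$ has dimension $D-8$. It is a summand of $H^2(Y,\QQ)$ with a complement of type $(1,1)$. Since $\sigma|_Y\neq0$, it contains the transcendental part of $H^2(X,\QQ)$, which is constant of rank $b_2-2$. From $R^if_*\oo_X=\Omega^i_B$ \cite{M2} we get $h^{2,0}(Y)=1$. So the orthogonal complement $V$ of the constant part has type $(1,1)$, and hence finite monodromy.

By the decomposition theorem, the transform of $IC(\VV_\CC)$ is the sum of a constant sheaf and a simple one. We must show that the latter has full support. Otherwise, by inversion, it is supported on a curve $\Gamma$, and the sum of $\VV_b$ and a constant space decomposes according to the points of $b^\vee\cap\Gamma$. These summands are permuted transitively. Since $\VV$ remains irreducible on subgroups of finite index, $\Gamma$ must be a line. Then $\VV$ is constant along a pencil of lines, contrary to Proposition \ref{general}.

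The last assertion is inversion. The constant part is $IH^1(B^\vee,V)$. By the decomposition theorem on the incidence variety, it is a summand of $IH^2(B,\VV)\subset H^3(X,\QQ)$.
\end{proof}

\begin{lem}\label{modp}
If $w\leq12$ and a prime $p\geq5$ divides $d$, then the elementary transvections act reducibly on $K[p]$.
\end{lem}
\begin{proof}
By Lemma \ref{radon} we have $r\leq2$ and $w-D\leq1$. The monodromy group of $V$ is a finite subgroup of $GL_r(\ZZ)$, so its order is prime to $p$. Hence the reduction $\overline V$ of $V$ modulo $p$ is irreducible, and $IH^1(b^\vee,\overline V)$ is the reduction of a lattice in $IH^1(b^\vee,V)$. By the Radon equivalence over $\FF_p$, it has at most one non-trivial composition factor. By the Brauer--Nesbitt theorem the same holds for $J[p]$.

Suppose that the elementary transvections act irreducibly on one of the planes $K[p]$ and $J[p]/K[p]$. Then either a fibre of kind (A) acts on that plane with order $3$, $4$ or $6$, or two fibres of kind (M), with $m\leq2$, act by transvections with different axes. In both cases the plane has a non-trivial composition factor. By Lemma \ref{mass}(3) this happens for $J[p]/K[p]$, so it does not happen for $K[p]$.
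\end{proof}

\subsection{Paramodular forms}
Let $\Gamma_d=Sp(\Lambda,\theta)$. A \emph{modular form of weight $(j,k)$} is a $\Gamma_d$-equivariant holomorphic section $F$ of $\Sym^jU\otimes(\det U)^k\otimes\rho$ on the Siegel space, where $\rho$ is a representation with finite image. The primitive vectors of type $e$ form one orbit and determine a boundary divisor. Let $\mu_e(F)\in\QQ$ be the order of $F$ along it, in a coordinate whose monodromy is $t_\delta$.

\begin{prop}\label{ineq}
Suppose that $F$ does not vanish identically on the family $J$. At a point of $\ell\cap\Delta$, the order of $F(J)$ is at least the sum of $\mu_e(F)$ over the elementary transvections of the fibre. Consequently
$$\sum_e\mu_e(F)\,w_e\leq j+3k.$$
\end{prop}
\begin{proof}
In case (M) the bundle $U$ is the canonical extension, and the boundary coordinate has order $m$. The claim follows.

In case (A), take a basis of $\Lambda\otimes\QQ$ adapted to $E\times E'$. Let $\left(\begin{smallmatrix}\tau_1&z\\z&\tau_2\end{smallmatrix}\right)$ be the period matrix and $x_1,x_2$ the corresponding one-forms. Both $z$ and $x_2$ are $O(t^{1/n})$, the latter by \eqref{neron}. Expand $F/(x_1\wedge x_2)^k$ in $z,x_1,x_2$, and let $c$ be the least total degree in $(z,x_2)$ that occurs. Then $F(J)$ has order at least $(k+c)/n$.

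An element $\gamma\in\Gamma_1(g)$ acts on $\tau_2$ as usual and divides $z$ and $x_2$ by $\gamma_{21}\tau_2+\gamma_{22}$. It changes $\tau_1$ and $x_1$ by terms of degree two in $(z,x_2)$. So for general $\tau_1$, a non-zero coefficient of degree $c$ is a modular form in $\tau_2$ of weight $k+c$, with values in $\rho$. The valence formula, applied to the norm of a general component, gives
$$\frac{k+c}{12}\geq\mu_\beta\quad(g=1),\qquad\frac{(g+1)(k+c)}{12}\geq\mu_\beta+\mu_{\beta/g}\quad(g>1).$$
Since $1/n=\varepsilon/12$, this proves the local claim.

The norm of a general component of $F(J)$ is a non-zero section of $\Sym^{ij}T_B\otimes\oo(3ik)$ for some $i>0$. The inequality follows, because $\Sym^aT_B\otimes\oo(b)$ has no sections when $a+b<0$.
\end{proof}

Let $\eta$ be the Dedekind function and $\vartheta_a=\vartheta(\tau,az)$, where $\vartheta$ is the odd Jacobi theta function. For $a,b>0$, the \emph{theta quark} $(a,b)$ is $\vartheta_a\vartheta_b\vartheta_{a+b}/\eta$. It has index $a^2+ab+b^2$.

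\begin{thm}[Gritsenko--Poor--Yuen {\cite[\S\S3, 8]{GPY}}]\label{GPY}
Let $\phi$ be one of the following Jacobi forms:
\begin{itemize}
\item $\eta^{24-3l}\vartheta_{a_1}\cdots\vartheta_{a_l}$ with $l\leq8$ and $\sum a_i^2=2d$, of weight $12-l$;
\item a product of three theta quarks of total index $d$, of weight $3$.
\end{itemize}
The Gritsenko lift of $\phi$ is a non-zero scalar form for $\Gamma_d$ of the same weight, with trivial character and no constant term. Its zero locus is a union of Humbert surfaces. It is a cusp form if $\phi$ is one.
\end{thm}

By Proposition \ref{general}, these lifts do not vanish identically on $J$. Moreover they satisfy
\begin{equation}\label{exact}
\mu_e\geq1\quad\text{whenever }\gcd(e,d/e)=1.
\end{equation}
Indeed, these boundary components are permuted by the Atkin--Lehner involutions \cite{GH}, which preserve the constant term. On each of them the lift is therefore a cusp form for $SL_2(\ZZ)$ of weight less than $12$, hence zero.

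\begin{cor}\label{bounds}
The following bounds hold.
\begin{enumerate}
\item For $d=1,2,3,4,5,8$ we have $w\leq30,24,18,21,15,15$ respectively.
\item For $d=4,8,12$, the sum of the $w_e$ with $\gcd(e,d/e)=1$ is at most $12$.
\item For $d\notin\{1,2,3,4,5,6,8,9,12\}$ we have $w\leq12$.
\item The values $d=3h^2$ with $h\geq3$, and $d=64h^2$, do not occur.
\end{enumerate}
\end{cor}
\begin{proof}
We recall the criterion of \cite{GSZ}. At a real number $x$, assign to $\vartheta_a$ the order $\frac12(\{ax\}-\frac12)^2$ and to $\eta$ the order $\frac1{24}$. Then $\phi$ is a cusp form if its total order is always positive. For the first kind of $\phi$, this holds if $l<8$ or if both $1$ and $2$ occur among the $a_i$. The order of a quark is non-negative, and it vanishes only if $ax\equiv bx\equiv\pm\frac13$ modulo $1$.

For (1) take $(a_i)=(1^2),(1^4),(1^6),(2,1^4),(2,1^6),(2^3,1^4)$, where exponents denote repetitions. For (2) take $(1^8),(3,1^7),(3^2,1^6)$ and use \eqref{exact}.

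Every odd positive integer except $1,3,5,7,11,13,19$ is a sum of six positive squares \cite[Ch.~6]{Gro}. Applying this to $2d-1^2-2^2$ gives (3).

For (4) it suffices to find a cusp form of weight $3$, since then $w\leq9$, contrary to Lemma \ref{radon}. Rescaling $z$ multiplies the index by a square. So it suffices to treat
$$27=13+7+7,\quad48=13+7+28,\quad75=13+31+31,\quad64=13+3+48,$$
and $3p^2$ for primes $p\geq7$. In the four displayed cases, the quark $(1,3)$ of index $13$ has positive order everywhere. By a theorem of Hurwitz \cite[Ch.~6]{Gro}, $p^2=a^2+b^2+c^2$ with $a,b,c>0$. Take the quarks $(a,a),(b,b),(c,c)$. A common zero of their orders would force $a,b,c$ to have the same $3$-adic valuation, and then $3\mid p$.
\end{proof}

\subsection{Translations}
Suppose that the elementary transvections act reducibly on $K[p]$. Then they fix some $\kappa\neq0$ in $K[p]$. Translation by $\kappa$ is a birational map $\tau$ of $X$ which preserves $\sigma$ and $L$. As the Picard number is two, $\tau$ is trivial on $H^2(X)$, and so it is an automorphism.

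Outside a finite subset of $B$, the section $\kappa$ lies in the identity component of the N\'eron model. So $\tau$ acts trivially there on the sheaves $R^if_*\QQ$. It has finite order, and $H^3(X,\QQ)$ injects into the cohomology of the complement of finitely many fibres. Hence $\tau$ is trivial on $H^3(X,\QQ)$.

The fixed locus of $\tau$ consists of $n$ points and a smooth surface $Z$, possibly empty. The components of $Z$ are $u$ $K3$ surfaces and some abelian surfaces. Let $\mathcal N$ be the normal bundle of $Z$, and put $\nu=\int_Zc_2(\mathcal N)$ and $s=\int_ZL\cdot M$.

\begin{lem}\label{lef}
In this situation the following hold.
\begin{enumerate}
\item $Z\cap Y$ is a union of singular curves of fibres, of total degree $s$. It contains the singular curves of every fibre with an elementary transvection that is non-trivial on $K[p]$. If $s=0$, then $Z$ is empty.
\item $12(252-N)=(p+1)n+12(p+2)u$.
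\item If $p\neq3$, then $2s\sqrt{N/d}=24u+3\nu$.
\item If $p=2$, then $n+8u+\nu=48$. If $p=5$, then $4n+2n'+20u+13\nu=60$ for some $0\leq n'\leq n$. If $p=7$, then $(n,u)\neq(0,0)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The translation acts freely on the smooth locus of each fibre. If $t_\delta$ is non-trivial on $K[p]$, then $\kappa$ is a multiple of $\delta/p$. It lies in the torus in case (M) and in $E'$ in case (A), so it fixes the singular curves pointwise. Finally, a symplectic surface cannot lie in a fibre.

(2) and (4). Write $\alpha=|1-\zeta|^2$ for a pair $\zeta^{\pm1}$ of normal eigenvalues. The Lefschetz numbers of $\oo_X$ and of $4\oo_X-\Omega_X$ are $3$ and $c_4/6$. So the holomorphic Lefschetz formula gives
\begin{align*}
3&=\sum_{\rm points}\frac1{\alpha\alpha'}+\sum_{Z_i}\Bigl(\frac{\chi(\oo_{Z_i})}\alpha+\Bigl(\frac3{\alpha^2}-\frac1{2\alpha}\Bigr)\int_{Z_i}c_2(\mathcal N)\Bigr),\\
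\frac{c_4}6&=\sum_{\rm points}\Bigl(\frac1\alpha+\frac1{\alpha'}\Bigr)+\sum_{Z_i}\Bigl(\chi(\oo_{Z_i})+\frac{c_2(Z_i)}\alpha\Bigr).
\end{align*}
We average over the non-trivial powers of $\tau$. The averages of $1/\alpha$ and $1/\alpha^2$ are $(p+1)/12$ and $(p+1)(p^2+11)/720$. For $p=5$, a point contributes $1/5$ or $3/10$ to the first formula. For $p=7$ and $n=u=0$, that formula would read $5\nu=9$. This gives (2) and (4).

(3) The Atiyah class is an element $a\in H^1(X,\Sym^3\Omega_X)$ \cite{Kapr}. The total contraction of $a\cup a$ by $\sigma$ is a universal multiple of $\iota c_2(X)\in H^2(\oo_X)$, where $\iota$ is contraction with $\sigma^{-1}$. By \eqref{HS},
$$\iota c_2(X)=2\sqrt N\,\overline\sigma/q(\sigma,\overline\sigma).$$
The class $a|_Z$ is $\tau$-invariant. For $p\neq3$ it therefore has components only in $\Sym^3\Omega_Z$ and $\Omega_Z\otimes\Sym^2\mathcal N^*$. These are the Atiyah classes of $T_Z$ and $\mathcal N$, and the second occurs three times in the contraction. Hence
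$$\iota c_2(X)|_Z=\iota\bigl(c_2(Z)+3c_2(\mathcal N)\bigr).$$
Since $\tau$ deforms with $X$, the intersection form on $Z$ restricts to a multiple of $q$ on $H^2(X)$. The factor is $s/q(L,M)=s/\sqrt d$. Multiplying by $\sigma$ and integrating over $Z$ gives (3).
\end{proof}

For $p=2$ these relations give
\begin{equation}\label{invol}
2s\sqrt{N/d}=12(N-240)+48u,\qquad4u\leq252-N.
\end{equation}

\section{Proof of Theorem \ref{main} in the cases $d\neq3,12$}\label{other}
We show that these cases do not occur.

\begin{lem}\label{irred}
The elementary transvections act irreducibly on $K[p]$ in each of the following cases:
\begin{enumerate}
\item $N>252$ and $p\mid d$;
\item $N=244,245,\dots,252$, and respectively $p=61,5,41,13,31,83,5,251,7$;
\item $d=8$ and $p=2$.
\end{enumerate}
\end{lem}
\begin{proof}
In (2) we have $p\mid d$, since $N/d$ is a square. Suppose that the action is reducible. Then Lemma \ref{lef}(2) has no solution in case (1), nor in case (2) with $p\geq13$. For $N=252$ it gives $n=u=0$, and for $N=250$ it gives $(n,u)=(4,0)$. Both contradict Lemma \ref{lef}(4).

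For $N=245$ we get $(n,u)=(0,1)$ or $(14,0)$. Lemma \ref{lef}(4) leaves only $(14,0)$ with $\nu=0$, so $s=0$. By Lemma \ref{lef}(1), all elementary transvections are then trivial on $K[5]$. So the whole group $K[5]\cong(\ZZ/5)^2$ acts on $X$, and by the same argument its non-trivial elements have only isolated fixed points. Since $c_4=84$ is prime to $5$, the group has a fixed point. But every subgroup $(\ZZ/5)^2\subset Sp_4(\CC)$ contains a non-trivial element fixing a plane, a contradiction.

If $d=8$, then $N=242$. Now \eqref{invol} reads $11s=24+48u$ with $u\leq2$, which has no solution.
\end{proof}

\subsection{Suppose that $N=256$}
Then $d=h^2$ and $\sum w_e/e=32/h$. By Lemmas \ref{irred} and \ref{mass}, for each $p\mid h$ at least four elementary transvections have $p\nmid e$, and at least four have $p\nmid d/e$. No prime $p\geq5$ divides $h$, by Corollary \ref{bounds}(3) and Lemma \ref{modp}.

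Suppose that $3\mid h$. The quotient $J'=J/K[h/3]$ has a polarization of type $(1,9)$, with kernel $K'$. Each elementary transvection is a positive power of a transvection of the lattice of $J'$. Let $w'_1$ and $w'_9$ count the resulting factors of types $1$ and $9$. Both numbers are at least $4$.

On $J'[3]/K'[3]$, all factors of type $1$ have the same non-zero image in the abelianization $\ZZ/3$ of $SL_2(\FF_3)$, and the other factors act trivially. Hence $3\mid w'_1$. In the same way $K'[3]$ gives $3\mid w'_9$. So $w'_1+w'_9\geq12$.

Now evaluate on $J'$ the lift of the cube of the quark $(1,1)$. By \eqref{exact} and Proposition \ref{ineq} we get $w'_1+w'_9\leq9$, a contradiction.

Thus $h$ is a power of $2$, and $h\leq4$ by Corollary \ref{bounds}(4). The other parts of that corollary exclude the remaining values.
\begin{itemize}
\item If $d=1$, then $w=32>30$.
\item If $d=4$, then $w_4\geq4$, $w_1\leq8$ and $w\leq21$. So $\sum w_e/e\leq27/2<16$.
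\item If $d=16$, then $w_{16}\geq4$ and $w\leq12$. The sum $\sum w_e/e$ equals $33/4$ if $w_1=8$, and it is at most $31/4$ otherwise. It is never $8$.
\end{itemize}

\subsection{Suppose that $N\neq256$ and $d\neq2,3,5,8,12$}
Since $N/d$ is a square, we have $d\neq1,4,6,9$. So $w\leq12$. Lemma \ref{radon} gives $b_2\leq5$, and hence $N\geq243$. The value $N=243$ is excluded by Corollary \ref{bounds}(4). For every other $N$, Lemma \ref{irred} applies to a prime $p\geq5$ dividing the square-free part of $N$. This contradicts Lemma \ref{modp}.

\subsection{Suppose that $d=5$ or $d=8$}
If $d=5$, then $N=245$. From $w_1+w_5/5=14$ and $w\leq15$ we get $w_5=0$. This contradicts Lemma \ref{irred}.

If $d=8$, then $\sum w_e/e=11$. Lemma \ref{irred} gives $w_8\geq4$, so $w_1\leq8$. Together with $w\leq15$ this gives $\sum w_e/e\leq10$, a contradiction.

\subsection{Suppose that $d=2$}
Then $N=242$ and $w_1+w_2/2=22$. Since $w\leq24$, we have $w_1\geq20$. Hence $3w_1+w_2\geq64$.

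We contradict this with a vector-valued form. On the surface with period matrix $(\Pi\mid\operatorname{diag}(1,2))$, consider the functions
$$\sum_{x\in\ZZ^2+(1/2,\,i/2)}\exp\bigl(\pi\sqrt{-1}\,({}^tx\Pi x+2\,{}^txv+x_1)\bigr),\qquad i=0,1.$$
They span the sections of the unique symmetric line bundle of class $\theta$ all of whose sections are odd \cite[\S4.6]{BL}. The Heisenberg group acts on them by a sign change and a transposition.

Let $\xi_0,\xi_1\in U$ be their differentials at $v=0$. By the theta transformation formula, this pair transforms with weight $(1,\frac12)$ through a finite group normalizing the Heisenberg group. Such a group permutes the six Heisenberg eigenlines. So
$$F=\xi_0\xi_1(\xi_0^4-\xi_1^4)$$
is a modular form of weight $(6,3)$.

At the boundary of type $1$, both $\xi_i$ have order at least $1/8$. At the boundary of type $2$, their orders are at least $0$ and $1/4$. Thus $\mu_1(F)\geq3/4$ and $\mu_2(F)\geq1/4$.

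If $F$ vanishes on a surface, then that surface contains a curve of class $\theta$, of arithmetic genus $3$, with a point of multiplicity at least $3$. This is impossible when the Picard number is one. So Proposition \ref{ineq} applies and gives $3w_1+w_2\leq60$, a contradiction.

\section{The singular fibres in the cases $d=3,12$}\label{twelve}
Now $N=243$ and $b_2\geq5$, so $w\geq12$. Put $J'=J$ if $d=3$, and $J'=J/K[2]$ if $d=12$. In both cases $J'$ has a polarization of type $(1,3)$.

Gritsenko and Nikulin \cite{GN} constructed a form $\Delta_1$ of weight $1$ for $\Gamma_3$, with a character, as the Borcherds product of $\phi_{0,3}=(\vartheta_2/\vartheta_1)^2$. It vanishes exactly on the polarized products of elliptic curves, and it has order $1/6$ along both boundary divisors.

Let $F_1=\Delta_1(J')$, viewed as a form for $\Gamma_d$. For $d=12$, a transvection of type $2$ or $6$ is the square of a transvection of the lattice of $J'$, and the others remain transvections. So $\mu_e(F_1)=1/3$ for $e=2,6$, and $\mu_e(F_1)=1/6$ otherwise.

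\begin{prop}\label{star}
We have $w_e=0$ whenever $3\mid e$, and $\sum\mu_e(F_1)w_e=3$. If $d=12$, then $w=15$.
\end{prop}
For $d=3$ this follows from $w_1+w_3/3=18$ and $w\leq18$. For the rest of this section let $d=12$, and put
$$a=w_1+w_3,\qquad b=w_2+w_6,\qquad c=w_4+w_{12}.$$
We know that $\sum w_e/e=9$ and $a+c\leq12$. The number $\sum\mu_e(F_1)w_e=(a+2b+c)/6$ is at most $3$. It is an integer, as we see by applying the character of $F_1$ to the product of all elementary transvections. So $a+2b+c$ is $12$ or $18$.

\subsection{Suppose that $a+2b+c=12$}
Then $b=0$ and $w=D=12$. So $b_2=5$, $b_3=0$, $r=1$, and all fibres over $\ell$ are irreducible. From $9\leq a+c/4$ we get $a\geq8$.

We claim that the elementary transvections act irreducibly on $K[2]$. Otherwise \eqref{invol} gives $u=0$ and $s=4$. A component of $Z$ is then an abelian surface, fibred with connected fibres over the normalization of a component of $\Delta$. That curve has genus one, hence degree at least $3$. Since $s=4$, it has degree $4$ and the fibres have degree $1$. Thus $w_{12}\geq4$ and $\sum w_e/e\leq8+\frac13$, a contradiction.

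Since $b=0$, every fibre of kind (A) acts on $J[2]$ with order $3$. So the monodromy group itself acts irreducibly on both $K[2]$ and $J[2]/K[2]$.

By Lemma \ref{radon}, $V$ is the sign system of a double plane, and $\VV$ is the first cohomology of the curves lying over the lines $b^\vee$. These have genus two, so the branch curve is a sextic. By the Brauer--Nesbitt theorem, $J[2]$ has the same non-trivial composition factors as the permutation module on the six branch points.

The monodromy on the points of each component of the sextic is the full symmetric group. Two factors of dimension two can therefore occur only if the sextic is a union of two cubics. Then $J[2]/K[2]$ is the standard representation attached to the projection of one cubic from a point. The sum of the ranks of $T_x-1$ on it is the branch degree of this triple cover, which is at most $6$. But by Lemma \ref{mass}(2) this sum equals $a\geq8$. So this case does not occur.

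\subsection{Suppose that $a+2b+c=18$}
Consider the following weak Jacobi forms of weight $0$ and index $12$:
$$\phi=\phi_{0,3}(\tau,2z),\qquad\xi=\vartheta_1\vartheta_6/(\vartheta_2\vartheta_3).$$
Write $\mathsf q=e^{2\pi i\tau}$ and $y=e^{2\pi iz}$. The polar terms are represented by the monomials $\mathsf q^ny^l$ with $l^2>48n$ and $0<l\leq12$. The product expansion of $\vartheta$ shows that they are
$$y^2+\mathsf q^2y^{10}\quad\text{for }\phi,\qquad y-\mathsf qy^7-\mathsf q^2y^{10}\quad\text{for }\xi.$$
The constant terms are $2$ and $-1$.

Let $H(l^2-48n,l)$ be the Humbert surface attached to $\mathsf q^ny^l$. The Borcherds product of $\phi$ is $F_1$. Let $\Psi$ be the Borcherds product of $\phi+2\xi$. By the product formula (\cite{GN}, \cite[\S3]{GPY}), $\Psi$ has weight $0$, it satisfies $\mu_1(\Psi)=\mu_{12}(\Psi)=1/4$, and
\begin{align*}
\operatorname{div}F_1&=H(1,1)+H(1,7)+H(4,2)+H(4,10),\\
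\operatorname{div}\Psi&=3H(1,1)-3H(1,7)+H(4,2)-H(4,10).
\end{align*}

The Atkin--Lehner involutions at $3$ and at $4$ multiply $l$ by $\pm7$ modulo $24$ \cite{GH}. They change the sign of $\operatorname{div}\Psi$, so they send $\Psi$ to a constant multiple of $\Psi^{-1}$. On the boundary they exchange the $3$-parts, respectively the $2$-parts, of $e$ and $12/e$. Hence
$$\mu_3(\Psi)=\mu_4(\Psi)=-1/4,\qquad\mu_2(\Psi)=\mu_6(\Psi)=0.$$

Apply Proposition \ref{ineq} to the two holomorphic forms $\Psi^{\pm1}F_1^3$. Since equality holds for $F_1$, we obtain
$$w_1+w_{12}=w_3+w_4=9-b.$$
The bound $a+c\leq12$ gives $b\geq3$. The equation $\sum w_e/e=9$ becomes
$$w_3=11w_{12}+4w_6+9(b-3).$$
As $w_3\leq9-b$, we get $b=3$ and $w_{12}=0$, and $(w_3,w_6)$ is $(0,0)$ or $(4,1)$.

In the second case $c=w_4=2$, so the action on $K[2]$ is reducible. Each of the two transvections of type $4$ contributes a curve of degree $3$ to $Z\cap Y$. Thus $s\geq6$, whereas \eqref{invol} gives $s=4$. So $w_3=w_6=w_{12}=0$ and $w=15$. This proves Proposition \ref{star}.

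\section{Proof of Theorem \ref{main} in the cases $d=3,12$}\label{three}
\subsection{Abelian surfaces of type $(1,3)$}
Fix a plane $P$ with the Heisenberg action of $K_0=(\ZZ/3)^2$. The sections of $\Sym^3T_P\otimes\omega_P$ are the cubic forms on $P^\vee$. The $K_0$-invariant ones form the Hesse pencil $\mathcal H=\langle G_1,G_2\rangle$.

Let $\mathcal M$ be the moduli space of $(1,3)$-polarized abelian surfaces $S$ that are not polarized products, with a symplectic identification of the kernel of the polarization with $K_0$ and a basis of $U$. It is smooth of dimension $7$. Write $(f_1,f_2)_3$ for the invariant skew pairing of binary cubics.

\begin{lem}\label{tensor}
There is a meromorphic modular form $\Phi=f_1\otimes G_1+f_2\otimes G_2$ for $\Gamma_3$, of weight $(3,-1)$ with values in $\mathcal H$, with the following properties.
\begin{enumerate}
\item It has poles only along the products, and $\mu_1(\Phi)\geq0$.
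\item It defines an open embedding of $\mathcal M$ in the quadric $\{(f_1,f_2)_3=0\}\subset\CC^8$.
\end{enumerate}
\end{lem}
\begin{proof}
A line bundle $\Theta$ in the class of the polarization defines an equivariant finite map $\pi\colon S\to P$ of degree $6$ \cite[\S10.1]{BL}. Put $\mathcal R=\pi_*\oo_S$ and $H=H^1(\oo_S)\cong U^*$. Duality gives a map $\lambda\colon\mathcal R\to\omega_P\otimes\det H$ for which $\langle x,y\rangle=\lambda(xy)$ is a perfect pairing.

As $H^1(\Theta)=0$, the Euler sequence gives
$$0\to\mathfrak{sl}_3\to\Hom(\Omega_P,\mathcal R)\to H\to0.$$
The group $K_0$ has no invariants in $\mathfrak{sl}_3$. So we get a canonical equivariant map $\mathcal E=\Omega_P\otimes H\to\mathcal R$, inducing the identity on $H^1$.

There are no non-zero maps from $\oo_P$, $\Omega_P$ or $\Sym^2\Omega_P$ to $\omega_P$. Hence $\lambda$ kills $1$ and $\mathcal E$. Moreover, comparing with the cup product on $H$, the pairing on $\mathcal E$ is the product of the two wedge products, up to a universal sign. In particular $\mathcal E$ is an orthogonal summand of $\mathcal R$.

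We define $\Phi$ as the cubic form $\lambda(x^3)$ on $\mathcal E$. By $K_0$-invariance it factors through $\Sym^3\Omega_P\otimes\Sym^3H$. So it lies in $\mathcal H\otimes\Sym^3U\otimes(\det U)^{-1}$. It is algebraic on $\mathcal M$ and independent of $\Theta$.

At a general boundary point of type $1$, the limit surface is a ruled surface $\PP(\oo\oplus\oo(v-0))$ over an elliptic curve, with two sections glued. The sections of $\Theta$ map each ruling onto the line joining two points of a plane cubic that differ by $v\neq0$. So they have no base points. The limit has trivial dualizing sheaf and $H^1(\Theta)=0$, and $H$ extends as the dual of the canonical extension of $U$. The construction therefore extends over this point, which proves (1).

For (2), trivialize $\omega_P\otimes\det H$ locally. Choose $\zeta\in\mathcal E^\perp$ with $\lambda(\zeta)=1$ and $\lambda(\zeta^2)=0$. For $x,y\in\mathcal E$ write
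$$xy=b(x,y)+x*y+\langle x,y\rangle\zeta,\qquad b(x,y)\in\oo_P,\quad x*y\in\mathcal E.$$
The product $*$ is determined by $\Phi$. The expression
\begin{equation}\label{assoc}
\lambda(x_1x_2x_3x_4)=\langle x_1*x_2,x_3*x_4\rangle+b(x_1,x_2)\langle x_3,x_4\rangle+\langle x_1,x_2\rangle b(x_3,x_4)
\end{equation}
is symmetric. In an orthonormal basis, this symmetry determines $b_{ij}$ and $b_{ii}+b_{jj}$ for $i\neq j$. So it determines $b$.

Given $z\in\mathcal E$, choose $x,y$ with $\langle x,y\rangle=1$ and $\langle y,z\rangle=0$. Then $(xy)z=x(yz)$ determines $\zeta z$, and $(xy)\zeta=x(y\zeta)$ determines $\zeta^2$. Thus $\Phi$ determines the $K_0$-algebra $\mathcal R$, and $\Phi$ is injective on $\mathcal M$.

Finally take $x=\alpha\otimes h$ and $y=\alpha\otimes h'$. They span an isotropic plane, so \eqref{assoc} gives
$$\langle x*x,y*y\rangle-\langle x*y,x*y\rangle=0.$$
Up to a non-zero constant, the left side is $(f_1,f_2)_3\,(h\wedge h')^2$ times the value at $\alpha$ of the Jacobian of the binary cubics induced by $G_1,G_2$. This Jacobian is generically non-zero, so $(f_1,f_2)_3=0$. The quadric is normal of dimension $7$, so (2) follows from Zariski's main theorem.
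\end{proof}

\subsection{Comparison with Debarre's fibrations}
Let $(A,\theta_A)$ be an abelian surface with a line bundle of type $(1,3)$. Let $J(A)$ be the family of the surfaces $\ker(\Jac C\to A)$ for general $C\in|\theta_A|$.

If $A$ is not a polarized product, then $J(A)$ is birational to a fourfold of type $\Kum_2$, with a Lagrangian fibration of type $(1,3)$ \cite{Deb,Yos}. The second cohomology of that fourfold contains $\theta_A^\perp\subset H^2(A)$. For very general $A$ its Picard number is two, so all the results above apply to it. If $A$ is a polarized product, then $J(A)$ is isotrivial and birational to the generalized Kummer fourfold of $A$.

\begin{prop}\label{debarre}
There are a surface $(A,\theta_A)$, not a polarized product, and an isomorphism $B\cong|\theta_A|$ under which $J'\cong J(A)$ at the generic point.
\end{prop}
\begin{proof}
By Proposition \ref{star}, the kernel of the polarization of $J'$ is constant, and equality holds in Proposition \ref{ineq} for $F_1$. So $F_1$ has no zeros off $\Delta$, and it has exactly the predicted orders along $\Delta$.

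Apply the local statement of Proposition \ref{ineq} to $\Phi(J')F_1^k$ with $k$ large. It shows that $\Phi(J')$ has no poles on $B$. Hence it is a section of $\mathcal H\otimes\Sym^3T_B\otimes\omega_B$, that is, a pair of cubic forms on $B^\vee$. Their restrictions to every line satisfy $(f_1,f_2)_3=0$. They are linearly independent: tensors of rank one have only one modulus, while the period map is generically finite.

Let $\mathcal P$ be the variety of all such pairs. The condition on lines says that the wedge of the two cubics lies in the summand $\mathbb S_{(5,1)}\CC^3$ of $\bigwedge^2\Sym^3\CC^3$. Rocchi \cite{Roc} proved that this linear section of the Grassmannian is the closure of the orbit of the Hesse pencil, which has dimension $8$. So $\mathcal P$ is irreducible of dimension $12$. By Lemma \ref{tensor}, there is an abelian scheme over an open subset of $\mathcal P\times B$ which restricts to $J'$ at our pair.

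The families $J(A)$ also give points of $\mathcal P$. They depend on $3+8+1$ parameters: the surface $A$, an isomorphism $B\cong|\theta_A|$, and the scale of $\sigma$. The pair of cubics determines $J(A)$, hence the transcendental Hodge structure of $A$, hence $A$ up to countably many choices. As the period map is generically finite, it also determines the other parameters up to finitely many choices. So these points fill a dense constructible subset of $\mathcal P$.

Consequently $J'$ is the special member of a family, over a pointed curve, whose general members are of the form $J(A_t)$. The total space of $J'$ is not uniruled. Indeed, a multisection gives a map $X\dashrightarrow J'$ that is an isogeny on general fibres, and the trace of $\sigma^2$ is a non-zero holomorphic four-form.

We now use the following theorem of \cite{KLSV}. A projective degeneration of \HK{} manifolds whose central fibre has a non-uniruled component is, after a finite base change, bimeromorphic to a smooth family of \HK{} manifolds.

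It follows that the monodromy on $H^2(A_t)$ is finite. So after base change $A_t$ has a polarized limit $A$. It also follows that the total space has only one non-uniruled divisorial valuation over the central point, because exceptional divisors over a smooth variety are uniruled. Therefore $J'$ and $J(A)$ define the same valuation.

The projective transformations $B\cong|\theta_{A_t}|$ thus induce a birational map of the central planes, which means that they converge. Hence $J'\cong J(A)$. Since $J'$ is not isotrivial, $A$ is not a polarized product.
\end{proof}

Let $\pi\colon A\to B^\vee$ be the finite map of degree $6$ defined by $|\theta_A|$.

\begin{lem}\label{reducible}
All curves in $|\theta_A|$ are reduced. If $A$ contains no elliptic curve of degree $2$, then only finitely many of them are reducible.

Otherwise all but finitely many of the reducible curves are parametrized by a smooth cubic $\Delta_0\subset B$. The map $\pi$ factors through a double cover $A\to\Sym^2\Delta_0$, branched along $\{\{v,v+t\}\}_{v\in\Delta_0}$ for some $t$. One of the following holds:
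\begin{enumerate}
\item $2t\neq0$, and the general curve over $\Delta_0$ is the union of an elliptic curve and a smooth curve of genus two;
\item $t=0$, the curves over $\Delta_0$ are unions of three elliptic curves, and $\pi$ is the quotient of $A=\{(v_1,v_2,v_3)\in\Delta_0^3:\sum v_i=0\}$ by $S_3$.
\end{enumerate}
In both cases the monodromy acts irreducibly on $J(A)[2]$.
\end{lem}
\begin{proof}
By the Hodge index theorem, in any decomposition of $\theta_A$ into two effective classes, one has square zero. An elliptic curve $E$ with $\theta_A-E$ effective has degree at most $3$, and degree $1$ would make $A$ a polarized product. It follows that all curves are reduced. Elliptic curves of degree $3$ occur in only finitely many members.

Let $E$ have degree $2$. Then $\theta_A-E$ is a principal polarization. The complementary elliptic curve $E^\perp$ meets $E$ in four points. For $v\in A/E$, let $E_v$ be the corresponding translate of $E$, and let $C_v$ be the unique curve with $E_v+C_v\in|\theta_A|$.

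A general point of $A$ lies on one curve $E_v$ and on two curves $C_v$. So $v\mapsto E_v+C_v$ embeds $A/E$ as a cubic $\Delta_0$. The map $x\mapsto\{v:x\in C_v\}$ is a double cover of $\Sym^2\Delta_0$ through which $\pi$ factors.

This cover is equivariant under translations by $E^\perp$. It has four ramification points on each $E_v$, and $E\cap E^\perp$ permutes them transitively. So the branch curve is a single orbit $\{\{v,v+t\}\}$. It meets each ruling in four points, so $t$ is not a point of order two.

The curve $C_v$ is a double cover of an elliptic curve, branched at the points $\{v,v\pm t\}$. It is smooth if $t\neq0$. If $t=0$, it is a singular theta divisor, hence a union of two elliptic curves, and this gives (2). Any other elliptic curve of degree $2$ meets $E$ once, by the Hodge index theorem. Hence it has degree $1$ for $\theta_A-E$, and it is one of these two curves.

For general $b\in B$, the curve $\pi^{-1}(b^\vee)$ is a double cover of an elliptic curve. Its six branch points are the $v$ for which $b$ lies on the line through $v$ and $v+t$. The map from $v$ to this line is birational onto a plane curve, because $t$ does not have order two. So the monodromy on the six points is $S_6$.

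The even subsets of these points, modulo complements, form an irreducible $\FF_2$-representation of dimension four. It is a subquotient of the two-torsion of the Jacobian. Since $A[2]$ is constant, it must be $J(A)[2]$.
\end{proof}

We can now exclude $d=12$. In that case $J'[2]$ contains the invariant plane $J[2]/K[2]$. So by Lemma \ref{reducible}, a general pencil in $|\theta_A|$ has only irreducible members. The blow-up of its six base points has Euler number $6$, and its general fibre has genus $4$. Comparing Euler numbers gives $D=6+12=18$. This contradicts $D\leq w=15$.

\subsection{End of the proof}
We now have $d=3$ and $J=J(A)$. It remains to identify the torsor. Let $k=\CC(B)$, let $\mathcal C\subset A\times B$ be the universal curve, and let $C/k$ be its generic fibre. The variety $\mathcal C$ is a $\PP^1$-bundle over $A$.

The generic fibre $X_k$ is a torsor under $J\subset\Jac C$. Let $W$ be the induced torsor under $\Jac C$. By the exact sequence
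$$\Br k\to\Br C\to H^1(k,\Pic C_{\bar k})\to H^3(k,\bar k^*)=0,$$
the image of $[W]$ comes from a class $\alpha\in\Br C$.

\begin{lem}
The class $\alpha$ can be chosen in $\Br\mathcal C=\Br A$.
\end{lem}
\begin{proof}
By Lemma \ref{reduced}, $X$ has a section over the strict henselization of $B$ along any curve $\Gamma$. So $\alpha$ vanishes over its fraction field. By Lemma \ref{reducible}, each prime divisor of $\mathcal C$ dominating $\Gamma$ has geometrically irreducible generic fibre. The residue of $\alpha$ along it is therefore pulled back from a character in $H^1(\CC(\Gamma),\QQ/\ZZ)$.

We first show that all components over $\Gamma$ give the same character. Only $\Gamma=\Delta_0$ needs attention. On the generic fibre of $\mathcal C\to A$, the sum of the corestricted residues is zero. If one character is placed on all components over a curve $\Gamma$, then its total contribution to this sum is pulled back from $\CC(B^\vee)$.

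In case (2) of Lemma \ref{reducible}, the three components are sections of $\mathcal C\to A$. If their characters are $\chi_i$, then $\sum\chi_i(v_i)$ is pulled back from $B^\vee$. So it is $S_3$-invariant. Thus $(\chi_1-\chi_2)(v_1)=(\chi_1-\chi_2)(v_2)$ on $\Delta_0^2$, which gives $\chi_1=\chi_2$. Likewise $\chi_1=\chi_3$.

In case (1), the elliptic component is a section of $\mathcal C\to A$. Let $\chi$ be the difference of the two characters. Its pull-back under $A\to A/E=\Delta_0$ comes from $B^\vee$.

Consider the surface of pairs $(x_1,x_2)\in A^2$ with $\pi(x_1)=\pi(x_2)$ and with distinct images $v_1,v_2\in\Delta_0$. The character $\chi(v_1)-\chi(v_2)$ vanishes on it. This surface is a $(\ZZ/2)^2$-cover of $\Delta_0^2$. It is the compositum of two double covers, branched along $v_1+2v_2=\pm t$ and along $2v_1+v_2=\pm t$.

Every non-trivial subcover ramifies along one of these curves. But $\chi(v_1)-\chi(v_2)$ ramifies only along fibres of the projections. So this character is zero, and $\chi=0$.

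We thus have one character on each curve $\Gamma$. All fibres of $\mathcal C\to B$ are reduced, so there are \'etale local sections at every point of $B$. Pulling $\alpha$ back along these sections shows that the characters satisfy reciprocity at every point. By the Artin--Mumford sequence \cite{AM}, they are the residues of a class in $\Br k$. Subtracting that class makes $\alpha$ unramified on $\mathcal C$.
\end{proof}

It follows that $W$ is a component of the scheme of $\alpha$-twisted line bundles on $C$. These are twisted sheaves on $A$ with a primitive Mukai vector $(0,\theta_A,*)$ of square $6$. For a general polarization, the Albanese fibres of the moduli space of stable twisted sheaves with this vector are of type $\Kum_2$; see \cite[Thm.~0.2]{Yos}, and \cite[Appendix]{DMMN} for the twisted case.

Let $X'$ be a general Albanese fibre. It is simply connected, so the supports of its sheaves are linearly equivalent. After a translation they lie in $|\theta_A|$. For the same reason, the rational map from $X'$ to $A$ induced by $W\to W/J\cong A_k$ is constant. So $X'$ is birational to a fibre of $W\to A_k$.

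The torsor $X_k$ is also such a fibre. All fibres over $A(k)=A(\CC)$ are isomorphic, because $\Pic^0A\subset(\Jac C)(k)$ maps onto $A$. Hence $X$ is birational to $X'$. By \cite{Huy} the two are deformation equivalent. This completes the proof of Theorem \ref{main}.\qed

\section{The fourfolds without an isotropic class}\label{last}
Theorem \ref{main} shortens Guan's list for a possible counterexample to Conjecture \ref{conj}.

\begin{cor}
Let $X$ be a \HK{} fourfold that is not of type $K3^{[2]}$ or $\Kum_2$. Then either $b_2=3$, or $b_2=4$, the Beauville--Bogomolov form is anisotropic, and $b_3$ is divisible by $8$.
\end{cor}
\begin{proof}
The form is anisotropic by Theorem \ref{main}, so $b_2\leq4$ by Meyer's theorem. Suppose that $b_2=4$. The Lie algebra $\mathfrak{so}(H^2(X,\QQ))$ acts on $H^3(X,\QQ)$ compatibly with the Hodge structures \cite{LL}. Since $H^{3,0}=0$, this representation is a sum of half-spin representations over $\CC$. So $H^3(X,\QQ)$ is a module over the even Clifford algebra. For an anisotropic form of signature $(3,1)$, this is a division algebra of dimension $8$ over $\QQ$.
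\end{proof}

No deformation of such a fourfold has a Lagrangian fibration, so our method does not reach it. Whether it exists remains open.

\begin{thebibliography}{DMMN}
\bibitem[And]{And} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).
\bibitem[AM]{AM} M. Artin, D. Mumford, \emph{Some elementary examples of unirational varieties which are not rational}, Proc. London Math. Soc. 25 (1972).
\bibitem[Bak]{Bak} B. Bakker, \emph{A short proof of a conjecture of Matsushita}, arXiv:2209.00604.
\bibitem[Bea]{Bea} A. Beauville, \emph{Vari\'et\'es k\"ahleriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983).
\bibitem[BL]{BL} C. Birkenhake, H. Lange, \emph{Complex abelian varieties}, 2nd ed., Springer, 2004.
\bibitem[Bry]{Bry} J.-L. Brylinski, \emph{Transformations canoniques, dualit\'e projective, th\'eorie de Lefschetz, transformations de Fourier et sommes trigonom\'etriques}, Ast\'erisque 140--141 (1986).
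\bibitem[Cam]{Cam} C. Camere, \emph{Symplectic involutions of holomorphic symplectic four-folds}, Bull. London Math. Soc. 44 (2012).
\bibitem[Deb]{Deb} O. Debarre, \emph{On the Euler characteristic of generalized Kummer varieties}, Amer. J. Math. 121 (1999).
\bibitem[DHMV]{DHMV} O. Debarre, D. Huybrechts, E. Macr\`i, C. Voisin, \emph{Computing Riemann--Roch polynomials and classifying hyper-K\"ahler fourfolds}, J. Amer. Math. Soc. 37 (2024).
\bibitem[Dia]{Dia} E. Dias, \emph{On the graded equations of $(1,3)$-abelian surfaces}, arXiv:1911.02315.
\bibitem[DMMN]{DMMN} Y. Dutta, D. Mattei, S. Muller, H. Nuer, \emph{Finite order symplectic birational self-maps on Kummer-type manifolds}, arXiv:2605.08062.
\bibitem[EM]{EM} P. Engel, M. Mauri, \emph{Hyperk\"ahler SYZ conjecture}, arXiv:2610.12277.
\bibitem[FWZ1]{FWZ1} J. Fu, S. Wang, Z. Zheng, \emph{Hyperk\"ahler fourfolds with $b_2=23$ are of $K3^{[2]}$ type}, arXiv:2612.04197.
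\bibitem[FWZ2]{FWZ2} J. Fu, S. Wang, Z. Zheng, \emph{The second Betti number of hyperk\"ahler manifolds in high dimensions}, arXiv:2612.20935.
\bibitem[GH]{GH} V. Gritsenko, K. Hulek, \emph{Minimal Siegel modular threefolds}, Math. Proc. Cambridge Philos. Soc. 123 (1998).
\bibitem[GN]{GN} V. Gritsenko, V. Nikulin, \emph{Automorphic forms and Lorentzian Kac--Moody algebras II}, Internat. J. Math. 9 (1998).
\bibitem[GPY]{GPY} V. Gritsenko, C. Poor, D. Yuen, \emph{Borcherds products everywhere}, J. Number Theory 148 (2015).
\bibitem[GSZ]{GSZ} V. Gritsenko, N.-P. Skoruppa, D. Zagier, \emph{Theta blocks}, arXiv:1907.00188.
\bibitem[Gro]{Gro} E. Grosswald, \emph{Representations of integers as sums of squares}, Springer, 1985.
\bibitem[Gua]{Gua} D. Guan, \emph{On the Betti numbers of irreducible compact hyperk\"ahler manifolds of complex dimension four}, Math. Res. Lett. 8 (2001).
\bibitem[HS]{HS} N. Hitchin, J. Sawon, \emph{Curvature and characteristic numbers of hyper-K\"ahler manifolds}, Duke Math. J. 106 (2001).
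\bibitem[Huy]{Huy} D. Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. 135 (1999); erratum, 152 (2003).
\bibitem[HX]{HX} D. Huybrechts, C. Xu, \emph{Lagrangian fibrations of hyperk\"ahler fourfolds}, arXiv:1902.10440.
\bibitem[HO]{HO} J.-M. Hwang, K. Oguiso, \emph{Characteristic foliation on the discriminant hypersurface of a holomorphic Lagrangian fibration}, Amer. J. Math. 131 (2009).
\bibitem[KV]{KV} L. Kamenova, M. Verbitsky, \emph{Lagrangian fibrations on hyperk\"ahler manifolds have no multiple fibers in codimension one}, arXiv:2609.14804.
\bibitem[Kapr]{Kapr} M. Kapranov, \emph{Rozansky--Witten invariants via Atiyah classes}, Compositio Math. 115 (1999).
\bibitem[Kap]{Kap} G. Kapustka, \emph{On irreducible symplectic $4$-folds numerically equivalent to $(K3)^{[2]}$}, arXiv:1004.3177.
\bibitem[Kim]{Kim} Y.-J. Kim, \emph{Multiplicity of codimension $1$ fibers in Lagrangian fibrations}, arXiv:2603.27283.
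\bibitem[KLSV]{KLSV} J. Koll\'ar, R. Laza, G. Sacc\`a, C. Voisin, \emph{Remarks on degenerations of hyper-K\"ahler manifolds}, Ann. Inst. Fourier 68 (2018).
\bibitem[LL]{LL} E. Looijenga, V. Lunts, \emph{A Lie algebra attached to a projective variety}, Invent. Math. 129 (1997).
\bibitem[Mar]{Mar} E. Markman, \emph{Lagrangian fibrations of holomorphic-symplectic varieties of $K3^{[n]}$-type}, arXiv:1301.6584.
\bibitem[M1]{M1} D. Matsushita, \emph{On singular fibres of Lagrangian fibrations over holomorphic symplectic manifolds}, Math. Ann. 321 (2001).
\bibitem[M2]{M2} D. Matsushita, \emph{Higher direct images of dualizing sheaves of Lagrangian fibrations}, Amer. J. Math. 127 (2005).
\bibitem[M3]{M3} D. Matsushita, \emph{On deformations of Lagrangian fibrations}, in: $K3$ surfaces and their moduli, Birkh\"auser, 2016.
\bibitem[OG]{OG} K. O'Grady, \emph{Irreducible symplectic $4$-folds numerically equivalent to $\mathrm{Hilb}^2(K3)$}, arXiv:math/0504434.
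\bibitem[Ou]{Ou} W. Ou, \emph{Lagrangian fibrations on symplectic fourfolds}, arXiv:1411.1377.
\bibitem[Roc]{Roc} E. Rocchi, \emph{The Hesse pencil variety}, arXiv:2510.16417.
\bibitem[Saw1]{Saw1} J. Sawon, \emph{Abelian fibred holomorphic symplectic manifolds}, Turkish J. Math. 27 (2003).
\bibitem[Saw2]{Saw2} J. Sawon, \emph{On the discriminant locus of a Lagrangian fibration}, Math. Ann. 341 (2008).
\bibitem[Yos]{Yos} K. Yoshioka, \emph{Moduli spaces of stable sheaves on abelian surfaces}, Math. Ann. 321 (2001).
\end{thebibliography}
\end{document}
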